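# Stable map complexity is almost linear in simplicial volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of connected codimension-two singular fibres of a stable map from a 3-manifold $M$ to the plane is at least a constant times the simplicial volume $\|M\|$. We prove that this bound is sharp for every $M$, up to a factor $\log^3(2+\|M\|)$. The same holds for shadow complexity, for which the previous upper bound was quadratic. The method also proves Gromov's linear null-cobordism conjecture up to a power of a logarithm, in every dimension.

## 1. Introduction

Let $M$ be a compact connected oriented 3-manifold whose boundary is empty or consists of tori. Its *stable map complexity* [IK] is
$$\operatorname{smc}(M)=\min_f\big(|\mathrm{II}^2(f)|+2|\mathrm{II}^3(f)|\big).$$
Here $f$ ranges over stable maps $M\to\mathbb R^2$ (S-maps if $\partial M\ne\emptyset$). The symbols $\mathrm{II}^2$ and $\mathrm{II}^3$ denote the two types of fibre in which one component contains two indefinite fold points. The *shadow complexity* $\operatorname{sc}(M)$ is the least number of vertices of a Turaev shadow of $M$.

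### Previous results

Costantino–Thurston [CT] and Ishikawa–Koda [IK] proved
$$\frac{v_{\rm tet}}{2v_{\rm oct}}\|M\|\le \operatorname{sc}(M)\le\operatorname{smc}(M),\tag{1}$$
where $v_{\rm tet}$ and $v_{\rm oct}$ are the volumes of the regular ideal tetrahedron and octahedron. Gromov [G3] independently found a linear lower bound for stable maps. Iwakura [Iw] recently extended the inequality to submersions with folds on the boundary.

How close is (1) to the truth? For closed graph manifolds all its terms vanish [Sa]. For hyperbolic surface bundles, Brock's theorem [Br] gives a linear upper bound on $\operatorname{sc}$, with a constant depending on the genus of the fibre. To my knowledge, the best general upper bounds are those of [CT]: $\operatorname{sc}(M)\le C\|M\|^2$, and a quadratic bound for stable maps of hyperbolic manifolds.

Costantino and Thurston also asked how many simplices are needed for a 4-manifold bounded by a 3-manifold with $n$ tetrahedra, and proved that $O(n^2)$ suffice. Gromov [G2] conjectured that null-cobordisms of bounded geometry can have linear volume in every dimension. The best known bounds are $O_\varepsilon(V^{1+\varepsilon})$ in the smooth category [CDMW, Appendix] and $O_\varepsilon(n^{1+\varepsilon})$ in the PL category [MW]; see [Li] for a recent account. These results do not directly bound shadow complexity, because a 4-manifold with a shadow must be built without 3-handles.

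### New results

**Theorem A.** There is a universal constant $C$ such that every compact connected oriented 3-manifold $M$ with empty or toroidal boundary satisfies
$$\operatorname{sc}(M)\le \operatorname{smc}(M)\le C\,\|M\|\log^3(2+\|M\|).$$

This follows from an efficient surgery description.

**Theorem B.** Suppose that such an $M$ has a triangulation with $n\ge2$ tetrahedra. Then there are a closed oriented surface $S$ and a link in $S\times S^1$ such that:

- the projection of the link to $S$ is generic and has $O(n\log^3n)$ crossings;
- $M$ is obtained from the link exterior by Dehn filling some of its boundary tori.

The *degree* of a simplicial complex is the largest number of simplices containing one vertex. A Riemannian manifold has *bounded geometry* if $|\sec|\le1$, its injectivity radius is at least 1, and any boundary has a product collar of width 1.

**Theorem C.** Let $k\ge1$. Put $e=k$ for unoriented bordism and $e=k+\lfloor k/4\rfloor$ for oriented bordism.

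1. Let $M$ be a closed null-bordant PL $k$-manifold, triangulated with $n$ top simplices and degree at most $D$. Then a subdivision of $M$ bounds a triangulated PL manifold with degree at most $C(k,D)$ and at most $C(k,D)\,n\log^e n$ simplices.
2. Let $M$ be a closed null-bordant smooth $k$-manifold with a metric of bounded geometry and volume $V$. Then $M$ is diffeomorphic to the boundary of a compact manifold of bounded geometry and volume at most $C(k)\,V\log^e(2+V)$.

In dimension three no degree hypothesis is needed, by Lemma 5.2. Thus every closed oriented 3-manifold with $n\ge 2$ tetrahedra bounds an oriented 4-manifold with $O(n\log^3n)$ simplices. Whether the logarithms in these theorems can be removed remains open.

### Method and credit

We map the cone on $M$ randomly to a product of trees, and cut it off where its sheets separate. This places $M$ in a small contractible complex of bounded degree (§3). We then construct a null-bordism over this complex (§4). In dimension three, the contraction of the complex lets us remove all 3-handles at bounded cost per handle (§6).

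Several ingredients have antecedents. Random thick embeddings are used in [GG], and Barrett–Hume [BH] embed graphs in higher-rank spaces with volume $O(n\log n)$. The rounding in Lemma 2.2 adapts an idea of [CDMW]. Section 4 is a quantitative form of Sullivan's resolution of singularities [Su]. The systems of loops in §6 resemble the cycle bases of Freedman–Hastings [FH].

## 2. Contractible complexes and chains

A *complex* is a finite simplicial complex. Its *size* $|K|$ is its number of simplices, and $K^{(p)}$ is its $p$-skeleton. For an integral chain $b=\sum b_\sigma\sigma$, put $\|b\|_1=\sum|b_\sigma|$.

The word "bounded" and the notation $O(\cdot)$ refer to constants depending only on the dimension and degree of the given triangulation. We often use the following **finite choice** principle. If the data of a solvable problem have bounded combinatorial size, there are only finitely many such problems up to isomorphism. We fix a solution of each, and these solutions have bounded size.

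Say that $K$ has *height at most $\ell$* if there are subcomplexes
$$\{\mathrm{pt}\}=K_0\subset K_1\subset\dots\subset K_\ell=K$$
and simplicial retractions $r_j:K_j\to K_{j-1}$ such that $\sigma\cup r_j(\sigma)$ is a simplex of $K_j$ for every simplex $\sigma$ of $K_j$.

**Lemma 2.1.** Such a complex is contractible. Each reduced integral $p$-cycle $z$ bounds a chain of norm at most $(p+1)\ell\|z\|_1$.

*Proof.* Each $r_j$ is linearly homotopic to the identity. After ordering the vertices, the corresponding chain homotopy is
$$[v_0,\dots,v_p]\mapsto\sum_i(-1)^i[r_jv_0,\dots,r_jv_i,v_i,\dots,v_p].$$
It has norm at most $p+1$, and $r_j$ does not increase norms. Add the $\ell$ homotopies. ∎

Let $T$ be the infinite rooted binary tree, with root $o$ and edges oriented away from $o$. The depth of an edge is the depth of its terminal vertex. The next lemma trades large coefficients for additional simplices.

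**Lemma 2.2.** Let $K$ have bounded degree and height at most $\ell$. Let $b$ be an integral $q$-chain whose boundary has bounded coefficients. Then there is a complex $K'\supset K$ of bounded degree, size $O(|K|+\|b\|_1)$ and height at most $\ell+O(\log(2+\|b\|_1))$, in which $\partial b$ bounds an integral chain with bounded coefficients.

*Proof.* For each $q$-simplex $\sigma$, let $h(\sigma)\ge0$ be the least integer with $2^{h(\sigma)}\ge|b_\sigma|$. For a vertex $v$, put $h(v)=\max_{\sigma\ni v}h(\sigma)$, or $0$ if there is no such $\sigma$.

The vertices of $K'$ are the pairs $(v,t)$, where $t$ is a vertex of $T$ of depth at most $h(v)$. A set of vertices spans a simplex if its two projections span simplices of $K$ and $T$. Identify $K$ with $K\times\{o\}$.

The degree of $K'$ is bounded. Its number of vertices is at most $\sum_v2^{h(v)+1}=O(|K|+\|b\|_1)$. Repeatedly moving the deepest $T$-coordinates to their parents proves the height bound.

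Let $a_\sigma$ be the 1-chain in $T$ with coefficient $\lfloor 2^{-i}b_\sigma\rfloor$ on every edge of depth $i\le h(\sigma)$, and zero on deeper edges. Using the standard triangulations of prisms, define
$$b'=b+(-1)^q\,\partial\sum_\sigma\sigma\times a_\sigma
=\sum_\sigma\sigma\times(b_\sigma o+\partial a_\sigma)+(-1)^q\sum_\sigma\partial\sigma\times a_\sigma .$$
Then $\partial b'=\partial b$.

At a vertex of depth $i<h(\sigma)$, the coefficient of $b_\sigma o+\partial a_\sigma$ is $\lfloor2^{-i}b_\sigma\rfloor-2\lfloor2^{-i-1}b_\sigma\rfloor\in\{0,1\}$. At depth $h(\sigma)$ it lies in $\{-1,0,1\}$. So the first sum has bounded coefficients.

For an edge $u$ of any depth $i$, we have $|a_\sigma(u)-2^{-i}b_\sigma|\le1$. The coefficient of $\tau\times u$ in the second sum therefore differs from $2^{-i}(\partial b)_\tau$ by at most the degree of $K$. It too is bounded. ∎

## 3. A small contractible complex containing $M$

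**Proposition 3.1.** Let $M$ be a closed triangulated PL $k$-manifold of bounded degree with $n$ top simplices. Then some subdivision $M'$ of $M$ is a subcomplex of a complex $K$ of bounded degree, height $O(\log n)$ and size $O(n\log^kn)$. If $M$ is oriented, its fundamental cycle $[M']$ bounds an integral chain in $K$ of norm $O(n\log^kn)$.

*Proof.* For bounded $n$, take the cone on $M$. So assume that $n$ is large.

After barycentric subdivision, the vertices are coloured $0,\dots,k$, and every top simplex $x$ has one vertex $x_i$ of each colour $i$. We still write $n$ for the number of top simplices, and put $L=\log_2n$. Let $d$ be a bound for the number of top simplices meeting a given one, itself included. We may assume $n>d$.

In the oriented case, let $\varepsilon(x)=\pm1$ compare the ordering $(x_0,\dots,x_k)$ with the orientation of $M$. Top simplices sharing a facet have opposite signs.

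**Step 1: random rays.** For each vertex $v$ of $M$, choose independently a uniformly random ray $\gamma_v:[0,\infty)\to T$ from the root.

The *level* of a vertex $q=(q_0,\dots,q_k)$ of $T^{k+1}$ is the vector $j=(j_0,\dots,j_k)$ of its depths. Write $|j|=\sum j_i$. Put
$$A(q)=\{x:\gamma_{x_i}\text{ passes through }q_i\text{ for every }i\}.$$
At each level these sets partition the top simplices. Call $q$ *heavy* if $|A(q)|>d$. The root is heavy, and moving a coordinate towards the root preserves heaviness.

Let $m_j$ be the number of heavy vertices of level $j$. If $q$ is heavy, $A(q)$ contains two disjoint simplices. Two given disjoint simplices lie in the same part at level $j$ with probability $2^{-|j|}$. Hence
$$\mathbb E\,m_j\le\min\{2^{|j|},\,n^22^{-|j|}\}=n\,2^{-\left||j|-L\right|}.\tag{2}$$

In the oriented case put $w(q)=\sum_{x\in A(q)}\varepsilon(x)$. Fix a level $j$ and let $a_i=2^{-j_i}$. Then
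$$\mathbb E\sum_{q\text{ of level }j}w(q)^2=\sum_{x,y}\varepsilon(x)\varepsilon(y)\prod_{i=0}^k\big(a_i+(1-a_i)\mathbf 1_{x_i=y_i}\big).$$
Expanding the product gives
$$\sum_{I\subset\{0,\dots,k\}}\ \prod_{i\notin I}a_i\prod_{i\in I}(1-a_i)\sum_{\tau\text{ with colour set }I}\Big(\sum_{x\supset\tau}\varepsilon(x)\Big)^2,$$
where the empty face is allowed. If some colour $i$ is missing from $I$, the innermost sum vanishes: pair the simplices $x$ across their facets opposite colour $i$. Only the full set $I$ contributes, so
$$\mathbb E\sum_{q\text{ of level }j}w(q)^2\le n.\tag{3}$$

Call a $(k+1)$-cube $Q$ of $T^{k+1}$ *heavy* if its vertex nearest the root is heavy. Let $w(Q)$ be the value of $w$ at the opposite vertex, which determines $Q$. There are $2^{k+1}m_j$ heavy cubes starting at level $j$. By (2), (3) and Cauchy–Schwarz, the expected sum of $|w(Q)|$ over these cubes is $O(n\,2^{-||j|-L|/2})$.

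At most $(s+1)^k$ levels have $|j|=s$, and
$$\sum_{s\ge0}(s+1)^k2^{-|s-L|/2}=O(L^k).$$
For $\ell=\lceil3L\rceil$, the expected number of heavy vertices with $|j|=\ell$ is at most $(\ell+1)^k/n$, which tends to zero. By Markov's inequality we can fix the rays so that every heavy vertex has $|j|<\ell$, and
$$\#\{\text{heavy cubes}\}=O(nL^k),\qquad \sum_{Q\text{ heavy}}|w(Q)|=O(nL^k).\tag{4}$$
The second estimate is omitted in the unoriented case.

**Step 2: the contractible complex.** Let $K^\circ$ be the complex whose simplices are the subsets of the vertex sets of heavy cubes. It has bounded degree and size $O(nL^k)$.

Let $K^\circ_s$ be the full subcomplex on the vertices all of whose depths are at most $s$. Let $r_s$ replace each coordinate of depth $s$ by its parent. Suppose that $\sigma\in K^\circ_s$ lies in a heavy cube starting at $q$. If $q_i$ has depth $s$, then the $i$th coordinate is constant on $\sigma$. For each such $i$, replace the $i$th edge of the cube by the edge ending at $q_i$. The resulting cube is heavy and contains $\sigma\cup r_s(\sigma)$. Thus $K^\circ$ has height at most $\ell$.

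**Step 3: the subdivision.** Regard the vertices of $M$ as a basis of a Euclidean space. The infinite cone $CM$ is the union of the orthants
$$O_x=\Big\{\sum t_ix_i:t_i\ge0\Big\},$$
which we divide into unit cubes. Define
$$F:CM\to T^{k+1},\qquad F\Big(\sum t_ix_i\Big)=(\gamma_{x_0}(t_0),\dots,\gamma_{x_k}(t_k)).$$
The definitions agree on common faces, and $F$ maps each cube isomorphically onto a cube.

Let $U$ be the set of $t\in CM$ such that $F(\lfloor t\rfloor)$ is heavy, where the floor is taken coordinatewise. In each orthant, $U$ is a finite union of boxes $\prod_i[0,j_i+1)$. So $U$ is a bounded open neighbourhood of the apex in $CM$.

Let $R$ be its closure and put $M'=R\setminus U$. Both are cubical subcomplexes. Triangulate their cubes in the standard way, by increasing chains of vertices.

If $t\in R$ and $0\le\lambda<1$, then $\lambda t\in U$. Hence each ray from the apex meets $M'$ exactly once. Radial projection maps the simplices of $M'$ onto linear simplices in $M$, and so identifies $M'$ with a subdivision of $M$.

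Every $k$-cube of $M'\cap O_x$ is the top of a column of unit cubes of $R\cap O_x\subset[0,\ell]^{k+1}$, in one of the $k+1$ coordinate directions. There are at most $(k+1)\ell^k$ columns, so $|M'|=O(nL^k)$. A point other than the apex lies in at most $d$ orthants, so $M'$ has bounded degree.

The map $F$ defines a simplicial map $R\to K^\circ$. If $t$ is a vertex of $M'$, then $q=F(t)$ is not heavy. An orthant $O_x$ contains one preimage of $q$ if $x\in A(q)$, and none otherwise. Therefore $F$ is at most $d$-to-one on the vertices of $M'$.

**Step 4: the mapping cylinder.** Form $K$ from $M'\sqcup K^\circ$ by adding the simplex $\sigma\sqcup F(\sigma)$, with its faces, for every $\sigma\in M'$. By Step 3, $K$ has bounded degree and size $O(nL^k)$. The retraction $F\cup\mathrm{id}$ shows that its height is at most $\ell+1$.

In the oriented case, the chain $\sum_x\varepsilon(x)[R\cap O_x]$ has boundary $\pm[M']$, because its faces in the coordinate hyperplanes cancel in pairs. Its image under $F$ is $\sum_{Q\text{ heavy}}w(Q)[Q]$, which has norm $O(nL^k)$ by (4). Finally, $[M']-F_*[M']$ bounds a prism chain of norm $O(|M'|)$. ∎

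## 4. Null-bordisms: proof of Theorem C

Call a map between the vertex sets of two complexes *controlled* if its fibres have bounded size and it sends adjacent vertices to vertices at bounded distance in the 1-skeleton.

**Proposition 4.1.** Under the hypotheses of Theorem C(1), there are:

- a compact triangulated PL manifold $W$ of bounded degree, oriented in the oriented case, whose boundary is a subdivision of $M$;
- a complex $K$ of bounded degree, height $O(\log n)$ and size $O(n\log^en)$;
- a controlled map $g$ from the vertices of $W$ to those of $K$.

This implies $|W|=O(|K|)$, and hence Theorem C(1).

*Proof.* Let $\Omega_i$ be the relevant PL bordism group. These groups are finitely generated. They are finite, except in the oriented case when $4\mid i$ [Wi]. Ignore orientations below in the unoriented case.

Start with $M'\subset K$ from Proposition 3.1. We use descending induction on $p=k,\dots,-1$, enlarging $K$ when necessary. At stage $p$ we have a complex $P$ of bounded degree such that:

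- **(a)** $K^{(p)}$ is a full subcomplex of $P$;
- **(b)** $P\setminus K^{(p)}$ is an oriented PL $(k+1)$-manifold whose boundary is a copy of $M'$, and no simplex meets both this boundary and $K^{(p)}$;
- **(c)** there is a controlled map $g$ from the vertices of $P$ to those of $K$ that is the identity on the vertices of $K^{(p)}$.

For $p=k$, attach $M'\times[0,2]$, triangulated in two layers, to $K^{(k)}$ along $M'\times\{2\}$. At $p=-1$ we can take $W=P$. It remains to pass from $p$ to $p-1$.

**The obstruction cycle.** For a $p$-simplex $\sigma$ of $K$, let $Z_\sigma$ be its link in $P$. By (a), this link misses $K^{(p)}$. By (b), it is a closed PL $(k-p)$-manifold, possibly empty. An orientation of $\sigma$ induces one on $Z_\sigma$. Put
$$z=\sum_\sigma[Z_\sigma]\,\sigma\in C_p(K;\Omega_{k-p}).$$
The links have bounded size, so the coefficients of $z$ belong to a fixed finite set.

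This chain is a reduced cycle. For $p>0$, the link in $P$ of a $(p-1)$-simplex $\rho$ of $K$ is a manifold away from the vertices corresponding to the simplices $\sigma\supset\rho$. The links of these vertices are the $Z_\sigma$. Removing small cones around them shows that $(\partial z)_\rho=0$. For $p=0$, remove small cones around the vertices of $K$ from $P$. This gives $\sum[Z_\sigma]=\pm[M]=0$.

**Filling the cycle.** We arrange that $z=\partial b$, with the coefficients of $b$ in a fixed finite set. Split $\Omega_{k-p}$ into cyclic groups. For the finite summands, contractibility of $K$ suffices.

For an infinite summand, Lemma 2.1 gives a filling of norm $O(|K|\log n)$. When $p=k$ we have $z=\pm[M']$, and we use instead the filling of norm $O(n\log^kn)$ from Proposition 3.1. Now apply Lemma 2.2. Add the $p$-skeleton of the enlarged complex to $P$, and extend $g$ by the identity.

The height of $K$ remains $O(\log n)$. Our bound on $|K|$ gains a factor $O(\log n)$ only in the oriented case, when $k-p$ is a positive multiple of four. This accounts for the exponent $e$.

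**Cancelling the obstruction.** For every $(p+1)$-simplex $\tau$ of $K$, take a closed triangulated manifold $V_\tau$ representing $b_\tau$, with new vertices. Attach the join $\partial\tau*V_\tau$ to $P$ along $\partial\tau$.

The part of this join outside $K^{(p)}$ is the manifold $V_\tau\times\mathbb R^{p+1}$. The attachment adds a disjoint copy of $V_\tau$ to $Z_\sigma$ for every facet $\sigma$ of $\tau$. Orient it so that it contributes $-\partial(b_\tau\tau)$ to $z$. After these attachments, every $Z_\sigma$ is null-bordant.

**Resolving.** For each $\sigma$, choose a triangulated null-bordism $B_\sigma$ of $Z_\sigma$, with $Z_\sigma$ as a full subcomplex and with new interior vertices. Replace the star $\sigma*Z_\sigma$ by $\partial\sigma*B_\sigma$.

Away from $\sigma$, this replaces $Z_\sigma\times[0,\infty)\times\mathbb R^p$ by $B_\sigma\times\mathbb R^p$, along the same boundary $Z_\sigma\times\mathbb R^p$. The result is again an oriented manifold there.

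No simplex of $P$ contains two $p$-simplices of $K$, so the replacements do not interfere. They remove all $p$-simplices of $K$ and leave $K^{(p-1)}$ full. They do not affect the first layer of the boundary collar. So (a) and (b) hold for $p-1$.

By finite choice, all $V_\tau$ and $B_\sigma$ have bounded size, so the degree remains bounded. Send their new vertices to a vertex of $\tau$ or $\sigma$, respectively. This preserves (c) and completes the induction. ∎

**Proof of Theorem C(2).** We use two comparison results from [MW, Appendix A], also stated in [CL, §5].

- A closed manifold of bounded geometry and volume $V$ has a smooth triangulation of bounded degree with $O(V)$ simplices.
- Every smoothing of a compact triangulated PL manifold $W$ of bounded degree has a metric of bounded geometry and volume $O(|W|)$.

It therefore suffices to make $W$ smoothable, extending the smoothing of $M$.

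We use standard smoothing theory [HM]. Concordance classes of smoothings of a PL manifold $Q$ correspond bijectively to those of $Q\times\mathbb R$, compatibly with boundaries. Smoothings can be glued when they are concordant on a bicollar, and concordant smoothings are diffeomorphic. A compact PL manifold has finitely many concordance classes of smoothings, since the groups $\pi_i(PL/O)$ are finite.

Repeat the induction with smooth bordism groups, which have the same finiteness properties. Carry along a smoothing of $P\setminus K^{(p)}$, starting with the product smoothing.

Each $Z_\sigma$ inherits a smoothing from an open subset $Z_\sigma\times\mathbb R^{p+1}$. The bordisms showing that $z$ is a cycle inherit compatible smoothings in the same way. Only finitely many smoothed links occur, so finite choice still applies. Choose $V_\tau$ and $B_\sigma$ smooth. The product smoothing of $B_\sigma\times\mathbb R^p$ agrees, up to concordance, with the existing one along $Z_\sigma\times\mathbb R^p$. Thus the smoothing extends at every step. ∎

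## 5. Bounded degree in dimension three

The first lemma is due to Gromov; see the proof of [MW, Corollary 2.1]. We include a combinatorial proof. A *zigzag* triangulation of a polygon is one by diagonals that form a path, so that at most two diagonals meet each corner.

**Lemma 5.1.** A triangulated 2-sphere of bounded degree with $v$ vertices bounds a triangulated ball of bounded degree and size $O(v)$.

*Proof.* Let $\mathcal T$ be the triangulation, and fix a large universal integer $r$. If $v$ is sufficiently large, partition a spanning tree into at least three subtrees, each with at least $r$ and boundedly many vertices. In the dual cell decomposition, erase the edges dual to the edges of these subtrees. The remaining graph is connected. It has $f\le v/r$ faces, each made of boundedly many old cells.

Prune its leaves and suppress its vertices of valence two. This gives a cubic graph with $2f-4$ vertices. Put two new vertices on each edge, triangulate each face by a zigzag, and subdivide barycentrically twice. The resulting triangulation $\mathcal T'$ has universally bounded degree and at most $Af$ vertices, for a universal $A$. Take $r\ge2A$, so that $\mathcal T'$ has at most $v/2$ vertices.

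By finite choice in each face, we can arrange that $\mathcal T$ and $\mathcal T'$ have a common subdivision cutting each triangle of either into boundedly many pieces. Take the product cells of $\mathcal T\times[0,\frac12]$ and $\mathcal T'\times[\frac12,1]$, with this subdivision on the middle level. Triangulate the vertical cells by coning, in order of dimension. The resulting shell has bounded degree and size $O(v)$.

Iterate, and cone off the final sphere of bounded size. The sizes decrease geometrically. The degrees stay bounded because the degree bound for $\mathcal T'$ is universal. ∎

**Lemma 5.2.** Let $E$ be a compact oriented 3-manifold with empty or toroidal boundary, triangulated with $n$ tetrahedra. Then $E$ is the exterior of a link in the 1-skeleton of a closed oriented triangulated 3-manifold of universally bounded degree and size $O(n)$.

*Proof.* After two barycentric subdivisions the triangulation is simplicial. Its dual cell decomposition, including the cells on $\partial E$, has $O(n)$ cells. Each vertex has valence at most four, and each edge lies in at most three 2-cells.

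On each boundary torus, choose simple closed edge paths $\mu,\lambda$ forming a homology basis. For example, take the fundamental cycles of the two edges left over by a spanning tree and a disjoint dual spanning tree. Attach a solid torus with meridian $\mu$, using one 2-cell and one 3-cell. Then $\lambda$ is isotopic to its core, so the curves $\lambda$ form the required link.

Triangulate all 2-cells by zigzags and subdivide twice barycentrically. The 2-skeleton now has bounded degree and size $O(n)$. Fill each 3-cell using Lemma 5.1, and subdivide twice more. ∎

## 6. Removing the 3-handles: proof of Theorem B

By Lemma 5.2, it suffices to treat the exterior of a link $\Lambda$ in the 1-skeleton of a closed connected oriented 3-manifold of bounded degree and size $O(n)$. In this section $M$ denotes that closed manifold.

Every closed oriented 3-manifold is null-bordant. Take $W$, $K$ and $g$ from Proposition 4.1, and put $N=|K|=O(n\log^3n)$. Give $M=\partial W$ its subdivided triangulation. It still contains $\Lambda$ in its 1-skeleton.

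**Step 1: a 2-handlebody.** In the second barycentric subdivision of $W$, let $X$ be the union of the stars of the barycentres of the vertices, edges and triangles of $W$. These stars are the 0-, 1- and 2-handles of a handle decomposition of $X$. They have bounded size.

For each tetrahedron $\tau$ of $W$, the set $\tau\setminus X$ is an open ball, whose boundary is a sphere in $\partial X$. These spheres cut $\partial X$ into:

- a copy of $M$ with a ball removed from each tetrahedron, which contains $\Lambda$;
- a five-times punctured $S^3$ for each 4-simplex of $W$.

The link $\Lambda$ misses the 2-handles.

Define a graph $\Gamma_W$ whose vertices are the 4-simplices of $W$ and the tetrahedra of $M$. It has one edge for each of the spheres above. That edge joins the two adjacent 4-simplices, or joins a boundary tetrahedron to its 4-simplex. We also include in $\Gamma_W$ the dual graph $\Gamma_M$ of $M$, which is connected.

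Choosing a vertex in each simplex turns $g$ into a controlled map from the vertices of $\Gamma_W$ to those of $K$.

**Step 2: adding shortcuts.** Form a graph $\Gamma$ from $\Gamma_W\sqcup K^{(1)}$ by joining every vertex $a$ of $\Gamma_W$ to $g(a)$. It has bounded valence and size $O(N)$.

Add to $X$ a 0-handle for each vertex of $K$. Add an orientation-compatible 1-handle for each edge of $\Gamma$ outside $\Gamma_W$. A foot belonging to a vertex $a$ of $\Gamma_W$ is placed in the corresponding piece of $\partial X$, inside the simplex $a$, and away from $\Lambda$, the spheres and the 2-handles. Each simplex receives boundedly many feet, so only bounded subdivision is needed.

Call the result $X^+$, and put $Y=\partial X^+$. Using the belt spheres of the new 1-handles, we now have a sphere in $Y$ for each edge of $\Gamma$ outside $\Gamma_M$. These spheres cut $Y$ into a punctured $M$ and punctured 3-spheres. The dual graph of this decomposition is $\Gamma/\Gamma_M$.

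Map $\Gamma$ into $Y$ as follows. Send each vertex to a point in its piece, inside its simplex or 0-handle. Send each edge to an arc that crosses its own sphere once, if it has one, and misses the other spheres. The arcs can avoid $\Lambda$. They can also avoid the 2-handles, which meet $Y$ in neighbourhoods of circles. Each choice takes place in a subcomplex of bounded size. By finite choice, each arc is polygonal with boundedly many segments.

**Step 3: an ordered system of short loops.** Let $K_j$ and $r_j$ be the filtration and retractions from the definition of height. The edges joining $v$ to $r_j(v)$, for vertices $v\in K_j\setminus K_{j-1}$, form a spanning tree of $K$.

Fix a tetrahedron $a_0$ of $M$. Let $\Gamma_0$ consist of this tree, the graph $\Gamma_M$, the edge from $a_0$ to $g(a_0)$, and the edges from $a$ to $g(a)$ for all 4-simplices $a$. Then $\Gamma_0/\Gamma_M$ is a spanning tree of $\Gamma/\Gamma_M$.

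We order the remaining edges as $e_1,\dots,e_m$ and assign a closed path to each.

1. First take the remaining edges of $K$, in the order in which they enter the filtration. For an edge $uv$ entering at $K_j$, use the path $u,v,r_j(v),r_j(u),u$, omitting constant steps.
2. Next take the edges from $a$ to $g(a)$, for tetrahedra $a\ne a_0$ of $M$, in order of distance from $a_0$ in $\Gamma_M$. Choose a neighbour $a'$ closer to $a_0$. Use the path $a,a',g(a'),\dots,g(a),a$, where the dots denote a shortest path in $K$.
3. Finally take the edges $aa'$ of $\Gamma_W$ outside $\Gamma_M$. Use the path $a,a',g(a'),\dots,g(a),a$.

The path assigned to $e_i$ uses $e_i$ exactly once. All its other edges lie in $\Gamma_0\cup\{e_1,\dots,e_{i-1}\}$. It has bounded length because $g$ is controlled. Since $\Gamma$ has bounded valence, each vertex of $\Gamma$ lies on boundedly many of these paths.

Perturb their images in $Y$ to disjoint knots $\kappa_1,\dots,\kappa_m$, missing $\Lambda$ and the 2-handles. Together these knots have boundedly many segments in each simplex. If $\Sigma_i$ is the sphere of $e_i$, then
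$$\kappa_i\text{ meets }\Sigma_i\text{ transversely once, and misses }\Sigma_j\text{ for }j>i.\tag{5}$$

**Step 4: surgery recovers $(M,\Lambda)$.** Let $Y_i$ be obtained by cutting $Y$ along $\Sigma_{i+1},\dots,\Sigma_m$ and capping with balls. Thus $Y_m=Y$. The manifold $Y_0$ is a connected sum of $M$ with 3-spheres along a tree, so $(Y_0,\Lambda)\cong(M,\Lambda)$.

By (5), the knots $\kappa_1,\dots,\kappa_i$ survive in $Y_i$. A regular neighbourhood of $\Sigma_i\cup\kappa_i$ is a punctured $S^1\times S^2$, in which $\kappa_i$ is a circle factor. It misses $\Lambda,\kappa_1,\dots,\kappa_{i-1}$. Any integral surgery on $\kappa_i$ turns this neighbourhood into a ball.

The complement of this neighbourhood is also the complement of a ball in $Y_{i-1}$, namely the two caps joined by a tube along the cut knot. So surgery on $\kappa_i$ changes $Y_i$ into $Y_{i-1}$ and preserves the link $\Lambda\cup\kappa_1\cup\dots\cup\kappa_{i-1}$. By descending induction, integral surgery on all the $\kappa_i$ changes $(Y,\Lambda)$ into $(M,\Lambda)$.

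**Step 5: drawing the link.** Let $X_1$ be the union of the 0- and 1-handles of $X^+$. Let $\mathcal L\subset\partial X_1$ consist of $\Lambda$, the knots $\kappa_i$, and the attaching circles of the 2-handles. By Step 4, surgery on $\mathcal L\setminus\Lambda$ gives $(M,\Lambda)$. The link $\mathcal L$ has boundedly many segments on each handle.

Build an oriented surface $S_0$ with a disc for each 0-handle and a band for each 1-handle. There is a PL homeomorphism $X_1\cong S_0\times D^2$ that respects handles. To construct it, first choose orientation-compatible identifications on the attaching 3-balls. Then extend over each handle, using the disc theorem and coning. By finite choice, the homeomorphism is linear on a subdivision of bounded size in each handle.

Take $D^2=[-1,1]^2$. The complement of the link $\beta=\partial S_0\times\{0\}$ in $\partial(S_0\times D^2)$ is $S_1\times S^1$, where $S_1$ is $S_0$ with an open collar added. The projection to $S_1$ is
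$$(x,z)\mapsto x\ \text{ on }S_0\times\partial D^2,\qquad (x,z)\mapsto(x,1-\|z\|_\infty)\ \text{ on }\partial S_0\times D^2.$$
It has boundedly many linear pieces on each handle.

Put $\mathcal L$ in general position, so that it misses $\beta$ and projects generically. Over each disc or band, together with the adjacent part of the collar, the projection has boundedly many segments. It therefore has boundedly many crossings there, and $O(N)$ crossings in total.

Compactify $S_1$ to a closed surface $S$ by adding one point at each end. The exterior of $\mathcal L\cup\beta$ is then the exterior in $S\times S^1$ of $\mathcal L$ together with the circle fibres over these points. Perturb each such fibre so that it projects to a small embedded circle. This adds no crossings. Filling all boundary tori except those of $\Lambda$, along the appropriate slopes, gives the exterior of $\Lambda$ in $M$. ∎

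## 7. Proof of Theorem A

A *branching* of a shadow is an orientation of its regions such that the three regions along a singular edge never all induce the same orientation on it. We use two results of Ishikawa and Koda.

- The number $\operatorname{smc}(M)$ equals the least number of vertices of a branched shadow of $M$ [IK, Theorem 2.2].
- It is subadditive under connected sum and under gluing along boundary tori [IK, §2].

The torus gluing construction, which comes from [CT, §3], also applies to two tori of the same component. It changes only collars of the two corresponding boundary circles of the shadow. One changes gleams and attaches discs along boundary-parallel circles, which realizes generators of $SL_2(\mathbb Z)$, and then identifies the two boundary circles. No vertex is created. We may always attach at least one disc. Each new disc can be oriented to satisfy the branching condition, whatever the orientations of the two adjacent regions.

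A disc and a pair of pants are branched shadows without vertices of their products with $S^1$. Every orientable Seifert manifold is glued from these two products along tori. Hence Seifert manifolds have $\operatorname{smc}=0$, and Dehn filling does not increase $\operatorname{smc}$.

Now let $\mathcal L\subset S\times S^1$ be a link whose generic projection has $c$ crossings. The mapping cylinder of the projection,
$$S\cup(\mathcal L\times[0,1])\subset S\times D^2,$$
is a shadow of its exterior with $c$ vertices; this is Turaev's construction [Tu]. Orient the regions in $S$ by the orientation of $S$, and orient the annuli arbitrarily. Along each singular edge, the two regions in $S$ induce opposite orientations. So the shadow is branched.

Consequently, Theorem B gives
$$\operatorname{smc}(E)=O(n\log^3n)\tag{6}$$
for every compact connected oriented $E$ with empty or toroidal boundary and $n\ge2$ tetrahedra.

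By the Jørgensen–Thurston theorem, proved in detail in [KR], the compact core of a complete orientable hyperbolic 3-manifold of finite volume $V$ is a Dehn filling of a manifold with $O(V)$ tetrahedra. By (6), its stable map complexity is $O(V\log^3(2+V))$.

Finally, geometrization decomposes $M$ along spheres and incompressible tori into Seifert pieces and hyperbolic pieces. Let $V_1,\dots,V_s$ be the volumes of the hyperbolic pieces. Then $\sum V_i=v_{\rm tet}\|M\|$ [G1, So]. Subadditivity gives
$$\operatorname{smc}(M)\le C'\sum_iV_i\log^3(2+V_i)\le C\,\|M\|\log^3(2+\|M\|).$$
Together with (1), this proves Theorem A. ∎
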